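# Learning constant-depth circuits under rapidly mixing distributions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Linial, Mansour and Nisan showed that, under the uniform distribution, constant-depth circuits are approximated by polynomials of polylogarithmic degree and can therefore be learned in quasi-polynomial time. We prove this for three families of dependent distributions: (1) Ising models with $\|J\|<1$, on any graph and with any external field; (2) spectrally independent Markov random fields of bounded degree, including the hard-core model throughout the uniqueness regime; and (3) spectrally independent distributions on the cube with bounded conditional marginals. We also extend Braverman's theorem to each family. The main tool is a speedup for block dynamics: on functions orthogonal to all polynomials of degree $j$, one block update contracts by a factor exponentially small in $j$.

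## 1 Introduction

The low-degree algorithm learns a function by fitting a polynomial to labeled examples. Linial, Mansour and Nisan [LMN93] proved that it learns $\mathsf{AC}^0$ in quasi-polynomial time from uniformly random inputs. Their proof relies on the Fourier basis, and extending it to inputs with dependent coordinates is a long-standing problem.

Gibbs distributions are the natural test case. Recent work handles bounded-degree models that have strong spatial mixing and polynomial volume growth [CGMV26], or that have an efficient local sampler [FYYZ26]. These conditions ask for more than the usual criteria for rapid mixing, and they exclude dense models. We show that spectral criteria for rapid mixing suffice.

We view a block update as erasure noise, as in Lee's analysis of $k$-Glauber dynamics [Lee23]. He adjoins independent erasure noise to the sample, splits a block update into single erasures, and transfers contraction between the resulting levels. The erasure step of a block update is also a random restriction, the standard tool for simplifying circuits. We apply a local-to-global argument to the *residual* of the best polynomial approximation. A restriction leaves a simple circuit, but it retains almost no information about the residual. Hence the residual is small.

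One of our examples is the Ising model on $\{\pm1\}^n$,
$$\mu_{J,h}(x)\propto\exp\Big(\tfrac12\langle x,Jx\rangle+\langle h,x\rangle\Big).$$
The diagonal of $J$ does not affect the model, so we take $J\succeq0$. Glauber dynamics mixes rapidly when $\|J\|<1$ [EKZ22]. This includes the Sherrington–Kirkpatrick model at inverse temperature $\beta<1/4$.

### 1.1 Main results

Let $\mu$ be a distribution on $\Omega=\prod_{i=1}^n\Omega_i$, where $|\Omega_i|\le q$ and $n,q\ge2$. Let $\mathcal V_j$ be the span of the functions that depend on at most $j$ coordinates, and put
$$\operatorname{err}_\mu(f,j)=\min_{P\in\mathcal V_j}\|f-P\|_{L^2(\mu)}.$$
Spectral independence is defined in Section 2.2. It holds whenever Glauber dynamics has optimal relaxation time under all pinnings.

**Theorem 1.1 (Erasure contracts high degrees faster).** *Let $\mu$ be $\eta$-spectrally independent and let $X\sim\mu$. Let $S\subseteq[n]$ omit each coordinate independently with probability $\delta\in(0,1)$. If $g\perp\mathcal V_j$ in $L^2(\mu)$, then*
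$$\mathbb E\big[\mathbb E[g(X)\mid S,X_S]^2\big]\le\exp\big(-(j+1)(\delta/e)^{\eta+1}\big)\,\|g\|^2.$$

The left side is the quadratic form of the block dynamics that resamples $S^c$. The case $j=0$ is a spectral gap bound. The theorem says that the exponent grows linearly with $j$.

**Theorem 1.2 (Approximation of circuits).** *Let $f:\Omega\to\{0,1\}$ be computed by a circuit of size $s$ and depth $d$. Let $0<\varepsilon<1/2$ and $L=\log(ns/\varepsilon)$. There is a universal constant $C$ such that $\operatorname{err}_\mu(f,j)\le\varepsilon$ in each of the following cases.*

1. *$\mu=\mu_{J,h}$ with $J\succeq0$ and $\|J\|<1$, and $j\ge(1-\|J\|)^{-2}(CL)^{d+2}$.*
2. *$\mu$ is an $\eta$-spectrally independent Markov random field on a graph of maximum degree $\Delta\ge1$, and $j\ge(e^4\Delta)^{\eta+1}(CL\log q)^{d+3}$.*
3. *$\mu$ is an $\eta$-spectrally independent distribution on $\{0,1\}^n$ with $\mu(X_i=a\mid X_{-i})\ge b>0$ for all $i,a$, and $j\ge(CL/b)^{Cd\eta}$.*

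Case 1 needs no bound on degrees, row sums or marginals. Case 2 allows hard constraints and arbitrary volume growth. It covers the hard-core model and antiferromagnetic two-spin systems at any fixed distance inside the uniqueness regime [ALO20, CLV20], and proper colorings with $q>11\Delta/6$ [BCC+22]. Case 3 assumes no graphical structure.

For Ising models, the result is not specific to circuits.

**Theorem 1.3 (Transfer from product distributions).** *Let $J\succeq0$ with $\|J\|<1$, and let $f:\{\pm1\}^n\to[-1,1]$. If $m\ge1$ and $j\ge125m/(1-\|J\|)^2$, then*
$$\operatorname{err}_{\mu_{J,h}}(f,j)\le\sup_{\pi\text{ product}}\operatorname{err}_\pi(f,m)+e^{-m}.$$

These bounds apply directly to the regression algorithm of [KKMS08], which is given no description of $\mu$.

> **Algorithm 1 ($L^1$ regression).** Given labeled examples $(x^{(a)},y^{(a)})$ and a degree $j$:
> 1. Find $P\in\mathcal V_j$ minimizing $\sum_a|P(x^{(a)})-y^{(a)}|$ by linear programming.
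> 2. Output $\mathbf 1[P\ge\theta]$, with $\theta$ chosen to minimize the empirical error.

**Corollary 1.4 (Learning).** *In each case of Theorem 1.2, with $d$ and the model parameters fixed, circuits of size $s$ and depth $d$ are agnostically learnable to excess error $\varepsilon$ in time $n^{\operatorname{polylog}(ns/\varepsilon)}$.*

*In case 1, Boolean functions of $k$ halfspaces are agnostically learnable in time $n^{O(k^2/\varepsilon^4)}$, and monotone functions in time $n^{O(\sqrt n/\varepsilon^2)}$.*

Because the degree is polylogarithmic in $1/\varepsilon$, we also obtain a dependent version of Braverman's theorem [Bra10].

**Theorem 1.5 (Marginals determine circuits).** *Let $\mu$ be as in any case of Theorem 1.2. There is $r=(\log(ns/\varepsilon))^{O(d^2)}$, with constants depending on the model parameters, such that the following holds. If $\nu$ has the same marginal as $\mu$ on every set of at most $r$ coordinates, then $|\mathbb E_\nu f-\mathbb E_\mu f|\le\varepsilon$ for every circuit $f$ of size $s$ and depth $d$.*

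We have not optimized the exponents. Our hypotheses concern all pinnings, and we do not know whether rapid mixing for $\mu$ alone is enough. Some mixing hypothesis is necessary, as Appendix A shows.

### 1.2 Related work

#### 1.2.1 Learning beyond the uniform distribution

The theorem of [LMN93] was extended to product distributions in [FJS91, BOW10]. Kanade and Mossel [KM15] proposed replacing the Fourier basis by eigenfunctions of Glauber dynamics.

The closest results are those of Chandrasekaran, Gaitonde, Moitra and Vasilyan [CGMV26] and Feng, Yang, Yu and Zhang [FYYZ26]. Both transfer the uniform-distribution theorem through a sampler with local dependencies, and their circuit results concern bounded-degree graphs. The first also treats monotone functions and halfspaces in high-temperature models. Our argument uses no sampler. To our knowledge, Theorems 1.2 and 1.5 are new in all three settings.

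For arbitrary pairs of distributions, matching small marginals does not fool $\mathsf{AC}^0$. The question of which sources have this property is studied in [BDF+22].

#### 1.2.2 Block dynamics and higher-order walks

Lee [Lee23] passes contraction from the top level downwards, assuming a functional inequality for $\mu$ alone. We also compare consecutive levels, but we follow one function upwards from the bottom level.

The inequality between adjacent levels comes from the local-to-global method of Kaufman and Oppenheim [KO20] and Alev and Lau [AL20]. Gotlib and Kaufman [GK23] give refinements for functions orthogonal to the low levels. Lemma 3.2 is a version of that argument for repeated noisy observations.

Miao and Yin [MY26] bound $\operatorname{err}_\mu(f,j)^2$ by a multiple of the Dirichlet form divided by $j+1$. They assume spectral stability under field dynamics, and use the bound to prove log-Sobolev inequalities. Their estimate decays as $1/j$, whereas Theorem 1.5 requires much smaller errors.

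#### 1.2.3 Localization

Lee treats erasure as a discrete counterpart of the Gaussian noise in the proximal sampler. For Ising models we use both noises at once. Gaussian noise makes the posterior a product distribution [BB19, EKZ22], and erasure detects the low-degree part of a function under that posterior. Our stability condition is that of Chen and Eldan [CE22]. Klartag and Putterman [KP23] prove a related monotonicity of Rayleigh quotients for log-concave measures.

## 2 Preliminaries

### 2.1 Polynomials and circuits

Circuits have AND and OR gates of unbounded fan-in. Their inputs are the indicators $\mathbf 1[x_i=a]$ and their negations. A polynomial of degree $j$ in these indicators lies in $\mathcal V_j$.

**Theorem 2.1 ([LMN93]).** *A circuit of size $M$ and depth $D$ on uniformly random bits has squared $L^2$ distance at most $2M\,2^{-m^{1/D}/20}$ from a polynomial of degree $m$.*

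Suppose the coordinates are partitioned into independent blocks. Every function has an orthogonal Efron–Stein decomposition $g=\sum_Tg^{=T}$ over sets $T$ of blocks. For a set $U$ of blocks,
$$\mathbb E[g\mid X_U]=\sum_{T\subseteq U}g^{=T}.$$
The sum $g^{\le m}=\sum_{|T|\le m}g^{=T}$ is the projection of $g$ onto the span of functions of at most $m$ blocks.

Let $\operatorname{err}^{(\ell)}(f,m)$ be the supremum of $\|f-f^{\le m}\|$ over all partitions into blocks of size at most $\ell$, and all distributions under which those blocks are independent.

### 2.2 Functional inequalities

A *pinning* of $\mu$ is its conditional distribution given feasible values on a subset of coordinates, possibly empty.

**Definition 2.2.** For $\eta\ge1$, the distribution $\mu$ is *$\eta$-spectrally independent* if every pinning $\nu$ satisfies
$$\operatorname{Var}_\nu\Big(\sum_iu_i(X_i)\Big)\le\eta\sum_i\operatorname{Var}_\nu\big(u_i(X_i)\big)\tag{1}$$
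for all functions $u_i:\Omega_i\to\mathbb R$.

This is the notion of [ALO20], with the constant shifted by one. Take $u_i=\mathbb E_\nu[F\mid X_i]$. Then $\sum_i\operatorname{Var}_\nu u_i=\operatorname{Cov}_\nu(F,\sum_iu_i)$, so Cauchy–Schwarz and (1) give
$$\sum_i\operatorname{Var}_\nu\big(\mathbb E_\nu[F\mid X_i]\big)\le\eta\operatorname{Var}_\nu F.\tag{2}$$

The Poincaré inequality $\operatorname{Var}_\nu F\le\eta\sum_i\mathbb E\operatorname{Var}_\nu(F\mid X_{-i})$ implies (1), by taking $F=\sum_iu_i$ [AJK+24].

**Theorem 2.3 ([EKZ22]).** *If $J\succeq0$ and $\|J\|<1$, then for every $h$ the model $\mu_{J,h}$ satisfies this Poincaré inequality with $\eta=1/(1-\|J\|)$.*

A *Markov random field* on a graph is a distribution proportional to a product of nonnegative functions on cliques. Under any pinning, the connected components of the unpinned vertices are independent.

## 3 Noise contracts high degrees $j$ times as fast

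We divide the noise into many identical increments and regard these as the coordinates to be erased. The contraction at each level controls the contraction at the next. Orthogonality to $\mathcal V_j$ forces strong contraction near the bottom, and this propagates upwards.

### 3.1 Tensorizing with noise

Fix a matrix $A$. Either $A=0$, or $\Omega=\{\pm1\}^n$ and $A$ is an $n\times n$ matrix. Independently of $X\sim\mu$, take a standard Brownian motion $B$ and a rate-one Poisson clock for each coordinate. We observe
$$Y_t=tAX+B_t,$$
and we observe $X_i$ whenever clock $i$ rings.

Let $\mathcal F_t$ be the information available at time $t$, and let $S_t$ be the set of clocks that have rung. The posterior of $X$ is
$$\mu_t(x)\propto\mu(x)\exp\Big(\langle Y_t,Ax\rangle-\tfrac t2|Ax|^2\Big)\mathbf 1[x_{S_t}=X_{S_t}].\tag{3}$$

Let $\kappa\ge0$ be continuous. The process is *$\kappa$-stable* on a time interval if, at each time $t$ in it, every possible posterior $\nu=\mu_t$ and every $F$ satisfy
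$$|\operatorname{Cov}_\nu(F,AX)|^2+\sum_i\operatorname{Var}_\nu\big(\mathbb E_\nu[F\mid X_i]\big)\le\kappa(t)\operatorname{Var}_\nu F.\tag{4}$$

An *increment of length $\tau$* records the change in $Y$ over an interval of that length, the set of clocks that ring in it, and the values they display. Given $X$, increments over disjoint intervals of equal length are independent and identically distributed.

**Lemma 3.1.** *Suppose the process is $\kappa$-stable on $[t,t+\tau]$, and put $\gamma=\int_t^{t+\tau}\kappa$. Condition on $\mathcal F_t$, and let $W,W'$ be two fresh increments of length $\tau$. If $u$ is bounded and $\mathbb Eu(W)=0$, then*
$$\mathbb E[u(W)u(W')]\le\gamma\,\mathbb E[u(W)^2].$$

*Proof.* Fix $F$, and let $M_v=\mathbb E_{\mu_v}F$ for $v\in[t,t+\tau]$. By Itô's formula applied to (3), the continuous part of this martingale is the integral of $\operatorname{Cov}_{\mu_v}(F,AX)$ against a standard Brownian motion. When clock $i$ rings, $M_v$ jumps to $\mathbb E_{\mu_{v-}}[F\mid X_i]$.

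The predictable quadratic variation of $M$ therefore grows at the rate on the left side of (4). Since $\mathbb E\operatorname{Var}_{\mu_v}F\le\operatorname{Var}_{\mu_t}F$, we get
$$\operatorname{Var}\big(\mathbb E[F\mid W]\big)\le\gamma\operatorname{Var}F.$$

Now take $F=\mathbb E[u(W)\mid X]$, which has mean zero. Then
$$\mathbb EF^2=\mathbb E\big[u(W)\,\mathbb E[F\mid W]\big]\le\sqrt{\gamma\,\mathbb Eu(W)^2\,\mathbb EF^2}.$$
Finally, $\mathbb E[u(W)u(W')]=\mathbb EF^2$ by conditional independence. ∎

### 3.2 Comparing consecutive levels

Fix a function $g$ that is nonzero in $L^2(\mu)$, and define
$$\phi(t)=\mathbb E\big[\mathbb E[g(X)\mid\mathcal F_t]^2\big].$$
This function is nondecreasing and at most $\|g\|^2$. It is positive for $t>0$, since with positive probability every clock has rung.

Fix a step $\tau$ and write
$$\phi_k=\phi(k\tau),\qquad r_k=1-\frac{\phi_{k-1}}{\phi_k},\qquad\gamma_k=\int_{(k-1)\tau}^{k\tau}\kappa.$$
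Thus $r_k$ is the fraction of the squared norm lost by erasing one of $k$ increments.

**Lemma 3.2.** *If the process is $\kappa$-stable on $[0,k\tau]$, then*
$$(k+1)\,r_{k+1}\ge(1-\gamma_k)\,k\,r_k.$$

*Proof.* Let $W_1,\dots,W_{k+1}$ be the first $k+1$ increments. By (3), conditioning on $\mathcal F_{l\tau}$ gives the same posterior as conditioning on $W_1,\dots,W_l$.

Let $g^{(l)}$ be the conditional expectation of $g(X)$ given all these increments except $W_l$, and put
$$\bar g=\frac1{k+1}\sum_{l=1}^{k+1}g^{(l)}.$$
Exchangeability gives $\mathbb E[g\bar g]=\phi_k$. Since $\bar g$ is a function of $W_1,\dots,W_{k+1}$, Cauchy–Schwarz gives
$$\phi_k^2\le\phi_{k+1}\,\mathbb E\bar g^2.\tag{5}$$

Condition on $W_1,\dots,W_{k-1}$, and let $c$ be the conditional mean of $g$. There is a single function $u$, of conditional mean zero, such that
$$g^{(k+1)}=c+u(W_k),\qquad g^{(k)}=c+u(W_{k+1}).$$
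Apply Lemma 3.1 and average over the conditioning:
$$\mathbb E\big[g^{(k)}g^{(k+1)}\big]\le\phi_{k-1}+\gamma_k(\phi_k-\phi_{k-1}).$$
All cross terms in $\mathbb E\bar g^2$ are equal, so
$$\mathbb E\bar g^2\le\phi_k-\frac k{k+1}(1-\gamma_k)(\phi_k-\phi_{k-1}).$$
Substitute this in (5) and divide by $\phi_k\phi_{k+1}$. ∎

### 3.3 Contraction starts at the bottom

**Lemma 3.3.** *If $g\perp\mathcal V_j$, then $\phi(t)=O(t^{j+1})$ as $t\to0$. The constant may depend on $\mu,A,g,j$.*

*Proof.* Let $\sigma=\sqrt t\le1$, let $Z$ be standard Gaussian, and put
$$\Lambda(x)=\exp\Big(\sigma\langle Z,Ax\rangle-\tfrac{\sigma^2}2|Ax|^2\Big).$$
By (3),
$$\phi(t)=\sum_S\mathbb P(S_t=S)\sum_z\mathbb E_Z\frac{\big(\mathbb E_\mu[g\,\mathbf 1_{X_S=z}\,\Lambda]\big)^2}{\mathbb E_\mu[\mathbf 1_{X_S=z}\,\Lambda]},$$
where $z$ ranges over feasible values of $X_S$.

The coefficient of $\sigma^k$ in $\Lambda$ is a polynomial in $x$ of degree at most $k$. Its contribution to the numerator vanishes when $k+|S|\le j$. Taylor's theorem gives, for a constant $C_0$,
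$$\big|\mathbb E_\mu[g\,\mathbf 1_{X_S=z}\,\Lambda]\big|\le C_0\,\sigma^{\max(j+1-|S|,\,0)}e^{C_0|Z|}.$$
After increasing $C_0$, the denominator is at least $C_0^{-1}e^{-C_0|Z|}$. Since $\mathbb P(S_t=S)\le t^{|S|}$, each of the finitely many terms is $O(t^{j+1})$. ∎

The constant in Lemma 3.3 depends on the dimension, but only the order of vanishing enters the next result.

**Theorem 3.4.** *Suppose the process is $\kappa$-stable on $[0,t_1]$, and let $K=\int_0^{t_1}\kappa$. If $g\perp\mathcal V_j$ and $0<t_0<t_1$, then*
$$\phi(t_0)\le(t_0/t_1)^{(j+1)e^{-K}}\,\|g\|^2.$$

*Proof.* Fix $0<a<j+1$. Take $\tau=t_1/N$ with $N$ large, and put $N_0=\lfloor t_0/\tau\rfloor$ and $k_0=\lceil2a\rceil$.

We first claim that $kr_k>a$ for some $k\le N_0$. Otherwise,
$$\phi(k_0\tau)=\phi(N_0\tau)\prod_{k=k_0+1}^{N_0}(1-r_k)\ge\phi(t_0/2)\prod_{k=k_0+1}^{N_0}\Big(1-\frac ak\Big)\ge c\,\tau^a,$$
where $c>0$ does not depend on $N$. For large $N$, this contradicts Lemma 3.3.

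Put $\Pi_N=\prod_{k=1}^N(1-\gamma_k)$. For large $N$ its factors lie in $[0,1]$, and $\Pi_N\to e^{-K}$. The claim and Lemma 3.2 show that $r_k\ge a\Pi_N/k$ for $N_0\le k\le N$. Hence
$$\phi(t_0)\le\phi\big((N_0+1)\tau\big)\le\phi(t_1)\exp\Big(-a\,\Pi_N\sum_{k=N_0+2}^N\frac1k\Big).$$
Let $N\to\infty$, and then let $a\to j+1$. ∎

*Proof of Theorem 1.1.* Take $A=0$. Every posterior is a pinning, so (2) gives stability with $\kappa\equiv\eta$. Put $t_0=\ln(1/\delta)$ and $t_1=t_0+1$. Then $S_{t_0}$ has the law of $S$. Since $\ln(t_1/t_0)\ge1/t_1\ge e^{-t_1}$, Theorem 3.4 gives
$$\phi(t_0)\le\exp\big(-(j+1)e^{-(\eta+1)t_1}\big)\|g\|^2.$$
It remains to note that $e^{-t_1}=\delta/e$. ∎

## 4 Low-degree approximation for Ising models

Throughout Sections 4 and 5, let $p=1-1/e$, so that $\ln(1/p)<0.46$. Let $R$ contain each coordinate independently with probability $p$.

### 4.1 Projecting from product posteriors

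A product posterior supplies a polynomial approximation whose coefficients depend on the observation. The next lemma removes this dependence.

**Lemma 4.1.** *Let $\mathcal G$ be a $\sigma$-field. Suppose that, given $\mathcal G$, the coordinates of $X$ split into independent blocks according to a $\mathcal G$-measurable partition. Let $R$ be independent of $(X,\mathcal G)$, and suppose that every $g\perp\mathcal V_j$ satisfies*
$$\mathbb E\big[\mathbb E[g\mid\mathcal G,R,X_R]^2\big]\le\alpha\|g\|^2.$$
*Let $\mathcal B$ be the event that some block has more than $\ell$ coordinates. If $|f|\le1$, then*
$$\operatorname{err}_\mu(f,j)\le\operatorname{err}^{(\ell)}(f,m)+\sqrt{\mathbb P(\mathcal B)}+\sqrt{p^{-m\ell}\alpha}.$$

*Proof.* Let $g$ be $f$ minus its projection onto $\mathcal V_j$. Then $g\perp\mathcal V_j$, and
$$\operatorname{err}_\mu(f,j)^2=\|g\|^2=\mathbb E[fg].$$

Condition on $\mathcal G$, outside $\mathcal B$, and take Efron–Stein decompositions under the posterior. Write $\|\cdot\|_{\mathcal G}$ for its $L^2$ norm. Any set of at most $m$ blocks is contained in $R$ with probability at least $p^{m\ell}$. Discarding the blocks that are only partly revealed can only decrease the second moment of the conditional expectation. Therefore
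$$p^{m\ell}\,\mathbb E\big[\mathbf 1_{\mathcal B^c}\|g^{\le m}\|_{\mathcal G}^2\big]\le\alpha\|g\|^2.\tag{6}$$

Outside $\mathcal B$, we also have
$$\mathbb E[fg\mid\mathcal G]\le\|f^{\le m}\|_{\mathcal G}\,\|g^{\le m}\|_{\mathcal G}+\operatorname{err}^{(\ell)}(f,m)\,\|g\|_{\mathcal G},$$
and $\|f^{\le m}\|_{\mathcal G}\le1$. The contribution of $\mathcal B$ to $\mathbb E[fg]$ is at most $\sqrt{\mathbb P(\mathcal B)}\,\|g\|$. Average, apply (6), and divide by $\|g\|$. ∎

### 4.2 Circuits under product distributions

We need the theorem of [LMN93] for arbitrary block distributions. It follows by a standard encoding; see also [BOW10].

**Lemma 4.2.** *Let $f$ be a circuit of size $s$ and depth $d$. Then $\operatorname{err}^{(\ell)}(f,m)\le2\varepsilon$ whenever*
$$m\ge\big(C(\log(ns/\varepsilon)+\ell\log q)\big)^{d+2}.$$

*Proof.* Generate each block from an independent uniform variable in $[0,1]$, using a step function with at most $q^\ell$ steps. Truncate each uniform variable to $r=\lceil\log_2(nq^\ell/\varepsilon^2)\rceil$ bits. This changes the resulting input with probability at most $\varepsilon^2$.

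Each circuit input is now a DNF with at most $2^r$ terms in the bits of one block. We obtain a circuit on uniform bits of depth $d+2$ and size at most $s+2nq(2^r+1)$. By Theorem 2.1, a polynomial $P$ of degree $m$ in these bits is within $\varepsilon$ of that circuit. Hence $P$ is within $2\varepsilon$ of $f(X)$.

Given $X$, the uniform variables are independent, and the law of each depends only on its own block. Thus $\mathbb E[P\mid X]$ is a sum of functions of at most $m$ blocks. It is within $2\varepsilon$ of $f$ by Jensen's inequality. ∎

### 4.3 Analysis for the Ising model

*Proof of Theorem 1.3.* Take $A=J^{1/2}$ and write $a=\|J\|$. We may assume $a>0$.

By (3), the posterior at time $t$ is an Ising model on the unrevealed set $U$, with interaction $(1-t)J_{U\times U}$. For $t\le3/2$, adding a multiple of the identity makes this matrix positive semidefinite with norm at most $|1-t|a$. By Theorem 2.3, the posterior satisfies (1) and (2) with
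$$\eta_t=\frac1{1-|1-t|a}.$$
In particular, its covariance matrix has norm at most $\eta_t$, so $|\operatorname{Cov}(F,AX)|^2\le a\eta_t\operatorname{Var}F$. The process is therefore stable with $\kappa(t)=(1+a)\eta_t$, and
$$\int_0^{3/2}\kappa\le\frac{1+a}a\ln\frac1{1-a}+2\le2\ln\frac1{1-a}+3.$$

Let $\mathcal G=\sigma(Y_1)$ and $R=S_1$. Given $Y_1$, the quadratic terms cancel and $X$ has independent coordinates. Apply Theorem 3.4 with $t_0=1$ and $t_1=3/2$. It verifies the hypothesis of Lemma 4.1 with
$$\alpha=(2/3)^{(j+1)e^{-3}(1-a)^2}\le e^{-2.5m}.$$
Take $\ell=1$. Then $\mathcal B$ is empty and $p^{-m}\alpha\le e^{-2m}$, which proves the theorem. ∎

*Proof of Theorem 1.2(1).* Combine Theorem 1.3 with Lemma 4.2 for $\ell=1$, and rescale $\varepsilon$. ∎

## 5 Low-degree approximation under spectral independence

Let $S$ omit each coordinate independently with probability $\delta$, and let $R$ be independent of $(X,S)$. Then $S\cup R$ omits each coordinate with probability $\delta/e$. For $g\perp\mathcal V_j$, Theorem 1.1 gives
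$$\mathbb E\big[\mathbb E[g\mid S,X_S,R,X_R]^2\big]\le\alpha\|g\|^2,\qquad\alpha=\exp\big(-(j+1)(\delta/e^2)^{\eta+1}\big).\tag{7}$$

### 5.1 Bounded-degree models

*Proof of Theorem 1.2(2).* Set
$$\delta=\frac1{e^2\Delta},\qquad\ell=\lceil\ln(n/\varepsilon^2)\rceil,\qquad\mathcal G=\sigma(S,X_S).$$
Given $\mathcal G$, the connected components of $S^c$ are independent. Take these as blocks, together with a singleton for each revealed vertex.

A vertex lies in at most $(e\Delta)^\ell$ connected sets of size $\ell+1$. Hence
$$\mathbb P(\mathcal B)\le n(e\Delta)^\ell\delta^{\ell+1}\le ne^{-\ell}\le\varepsilon^2.$$

Choose $m=\lceil(CL\log q)^{d+2}\rceil$ large enough for Lemma 4.2. If $j\ge2m\ell(e^4\Delta)^{\eta+1}$, then (7) gives
$$p^{-m\ell}\alpha\le e^{-m\ell}\le\varepsilon^2.$$
Lemma 4.1 yields $\operatorname{err}_\mu(f,j)\le4\varepsilon$. Since $\ell=O(L)$, rescaling $\varepsilon$ completes the proof. ∎

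### 5.2 Models with bounded marginals

Here the posterior need not be a product. Instead, we restrict until the circuit becomes a shallow decision tree.

We use Razborov's encoding proof of Håstad's switching lemma [Hås86], in the following combinatorial form [Bea94]. Fix a DNF of width $w$, and consider the restrictions $\rho$ under which it has no decision tree of depth less than $w$. There is an injection $\rho\mapsto(\rho',c)$ on these restrictions such that:

- $\rho'$ extends $\rho$ by fixing exactly $w$ more variables;
- $c$ belongs to a fixed set of size at most $(4w)^w$.

**Lemma 5.1.** *Let $\mu$ be a distribution on $\{0,1\}^n$ with $\mu(X_i=a\mid X_{-i})\ge b$ for all $i,a$. Let $w\ge1$ and $\delta=(b/16w)^d$. With probability at least $1-s2^{-w}$, fixing the coordinates in $S$ to $X_S$ reduces a given circuit of size $s$ and depth $d$ to a decision tree of depth at most $w$.*

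*Proof.* First consider a DNF of width $w$. Leave each variable free with probability $\beta=b/(16w)$, and fix the others according to $\mu$.

Given any partial assignment, specified values on $w$ further variables have probability at least $b^w$. The encoding therefore satisfies
$$\mathbb P(\rho)\le\Big(\frac\beta{(1-\beta)b}\Big)^w\mathbb P(\rho').$$
Summing over $(\rho',c)$ bounds the probability of failure by $(4(1-\beta))^{-w}\le2^{-w}$.

Apply $d$ such restrictions in succession. At each stage, the conditional distribution of the free variables has the same marginal bound $b$. If the inputs to a gate are decision trees of depth at most $w$, then the gate or its negation is a DNF of width $w$. So each stage reduces the gates at the next height to such trees, except with probability $2^{-w}$ per gate. The composite restriction has the law of $(S,X_S)$. ∎

*Proof of Theorem 1.2(3).* Set $w=\lceil\log_2(s/\varepsilon^2)\rceil$ and take $\delta$ from Lemma 5.1. Let $\mathcal B$ be the event that the restricted function has no decision tree of depth at most $w$. Then $\mathbb P(\mathcal B)\le\varepsilon^2$.

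Outside $\mathcal B$, choose such a tree as a function of $(S,X_S)$, and let $\Gamma$ be the set of variables it queries on input $X$. Define
$$\widehat f=\mathbf 1_{\mathcal B^c}\,f(X)\,\mathbf 1[\Gamma\subseteq R]\,p^{-|\Gamma|}.$$
This is a function of $(S,X_S,R,X_R)$: run the tree, and return zero if it queries a variable outside $R$. Moreover,
$$\mathbb E[\widehat f\mid S,X]=\mathbf 1_{\mathcal B^c}f(X),\qquad\mathbb E\widehat f^{\,2}\le p^{-w}.$$

Let $g$ be $f$ minus its projection onto $\mathcal V_j$. By (7) and Cauchy–Schwarz,
$$\|g\|^2=\mathbb E[\widehat fg]+\mathbb E[\mathbf 1_{\mathcal B}fg]\le\big(\sqrt{p^{-w}\alpha}+\varepsilon\big)\|g\|.$$
If $j\ge2w(e^2/\delta)^{\eta+1}$, then $p^{-w}\alpha\le e^{-w}\le\varepsilon^2$, and so $\|g\|\le2\varepsilon$. This threshold for $j$ is at most $(CL/b)^{Cd\eta}$. Rescaling $\varepsilon$ completes the proof. ∎

## 6 Learning and bounded indistinguishability

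### 6.1 Learning

We use the guarantee of [KKMS08], which holds for any input distribution; see also [BOW10] for general alphabets. Suppose $\operatorname{err}_\mu(f,j)\le\varepsilon$ for every $f$ in a class. Then Algorithm 1, run on $\operatorname{poly}((nq)^j/\varepsilon)$ examples with arbitrary labels, has expected error at most that of the best function in the class plus $O(\varepsilon)$.

*Proof of Corollary 1.4.* The statement for circuits follows from Theorem 1.2.

Under any product distribution $\pi$, a Boolean function of $k$ halfspaces satisfies $\operatorname{err}_\pi(f,m)^2=O(k/\sqrt m)$ [BOW10]. A monotone Boolean function satisfies $\operatorname{err}_\pi(f,m)^2=O(\sqrt n/m)$ [BT96]. Apply Theorem 1.3 to these two bounds. ∎

### 6.2 Circuits are determined by small marginals

We follow Braverman's argument, with Theorem 1.2 in place of the Fourier tail bound. His other ingredient already holds for arbitrary distributions.

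**Lemma 6.1 ([Bra10]).** *Let $\rho$ be any distribution on $\Omega$, and let $f$ be a circuit of size $s\ge nq$ and depth $d$. Put $D=(C\log(s/\varepsilon))^{Cd}$. There are $P_0\in\mathcal V_D$ and a circuit $\mathcal E$, of depth at most $d+C$ and size at most $(sD)^C$, such that*
$$\|P_0\|_\infty\le2^D,\qquad\rho(\mathcal E=1)\le\varepsilon,\qquad P_0=f\ \text{ on }\{\mathcal E=0\}.$$

*Proof of Theorem 1.5.* Increase $s$ to $nq$ if necessary, and apply Lemma 6.1 with $\rho=(\mu+\nu)/2$. Both $\mu$ and $\nu$ give probability at most $2\varepsilon$ to $\{\mathcal E=1\}$.

By Theorem 1.2, there is $Q$ of degree $D^{O(d)}$ with
$$\|\mathcal E-Q\|_{L^2(\mu)}\le\varepsilon2^{-D}.$$
Put $F=f\vee\mathcal E$ and $P=P_0(1-Q)$. Then $P=0$ wherever $F=0$. Since $F-P_0(1-\mathcal E)=\mathcal E$, we also have
$$\|F-P\|_{L^2(\mu)}\le\sqrt{2\varepsilon}+\varepsilon.$$

The polynomial $P_-=1-(1-P)^2$ satisfies $F-P_-=(F-P)^2$ at every point of $\Omega$. Its degree is $D^{O(d)}$, and we take $r$ to be this degree. Then $\mathbb E_\nu P_-=\mathbb E_\mu P_-$, so
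$$\mathbb E_\nu f\ge\mathbb E_\nu F-2\varepsilon\ge\mathbb E_\mu P_--2\varepsilon\ge\mathbb E_\mu F-8\varepsilon\ge\mathbb E_\mu f-8\varepsilon.$$
Apply the same argument to $1-f$, and rescale $\varepsilon$. ∎

## Appendix A. Comparison with bounded marginals alone

Lemma 5.1 uses only the marginal bound. The following example shows that Theorem 1.2(3) nevertheless fails without spectral independence.

**Proposition A.1.** *For infinitely many $n$, there are a distribution $\mu$ on $\{0,1\}^n$ with all conditional marginals at least $1/4$ and a polynomial-size DNF $f$ such that*
$$\operatorname{err}_\mu(f,j)\ge\tfrac14\qquad\text{for all }j\le c\sqrt{n/\log n},$$
*where $c>0$ is a universal constant.*

*Proof.* Approximating $\mathrm{OR}_N$ uniformly within $1/3$ requires degree $\Omega(\sqrt N)$ [NS94]. By linear programming duality, there is a distribution of $Z\in\{0,1\}^N$ under which every polynomial of degree at most $c'\sqrt N$ has $L^1$ error at least $1/3$.

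Let $k$ be the least odd integer that is at least $8\ln(12N)$. Form $X$ by making $k$ copies of each bit of $Z$ and flipping each copy independently with probability $1/4$. Then $n=Nk$, and all conditional marginals of $X$ are at least $1/4$.

Let $f$ be the OR of the majorities of the $N$ groups of copies. It has a DNF of size $O(N2^k)=\operatorname{poly}(n)$. By Hoeffding's inequality, $f(X)\ne\mathrm{OR}(Z)$ with probability at most $Ne^{-k/8}\le1/12$.

If $P$ has degree $j\le c'\sqrt N$, then $\mathbb E[P(X)\mid Z]$ has degree at most $j$ in $Z$. Jensen's inequality gives
$$\|f-P\|_{L^2(\mu)}\ge\mathbb E\big|\mathrm{OR}(Z)-\mathbb E[P(X)\mid Z]\big|-\tfrac1{12}\ge\tfrac14.\qquad∎$$
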